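\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rank}{rank}
\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BP}{\mathbb P}\newcommand{\BK}{\mathbb K}\newcommand{\BT}{\mathbb T}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CD}{\mathcal D}
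\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}\newcommand{\CX}{\mathcal X}
\newcommand{\Ga}{\Gamma}\newcommand{\De}{\Delta}\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}\newcommand{\ga}{\gamma}\newcommand{\de}{\delta}
\newcommand{\om}{\omega}\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\mathrm{sg}}\newcommand{\wh}{\widehat}

\begin{document}
\title{Affine $Y$-Systems, Twisted McKay Graphs, and Cluster Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Galashin and Pylyavskyy that the $Y$-system of every quiver of affine $\boxtimes$ affine type is Liouville integrable, on the locus where this system is autonomous. The Hamiltonians are built from generating functions of Euler characteristics of varieties of lattices in modules over a 3-Calabi-Yau algebra. To obtain the algebra we show that every such quiver is the McKay quiver of a class of projective representations of a finite subgroup of $SL_2\times SL_2$. To show that there are enough Hamiltonians we determine their leading terms from a moduli space of semistable modules, which in general is singular.
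\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove that all $Y$-systems of affine $\boxtimes$ affine type are integrable. A pair of commuting bipartite graphs $\Ga$, $\De$ on one vertex set defines a recurrence, its $Y$-system, which is a composition of cluster transformations. For products of finite Dynkin diagrams this recurrence is periodic \cite{Kel}. Galashin and Pylyavskyy classified the pairs all of whose components are affine Dynkin diagrams, finding 40 infinite families and 13 exceptional cases, and conjectured that their $Y$-systems are Arnold-Liouville integrable \cite{GP}. Each of these systems has a conserved monomial $q$ which serves as the step of a $q$-difference equation, and for generic $q$ the smallest of them is a $q$-Painlev\'e equation \cite{BGM}. As for dimer models, the conjecture is therefore to be read on the autonomous locus $q=1$. Our main result, Theorem \ref{thm:main}, is that on this locus every affine $\boxtimes$ affine $Y$-system has $\frac12\rank(\Ga-\De)$ Poisson commuting first integrals which are independent on a generic symplectic leaf.

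When all components are cycles the quiver is dual to a bipartite graph on a torus, and integrability is provided by the dimer systems of Goncharov and Kenyon \cite{GK}. Closely related systems come from double Bruhat cells of loop groups \cite{W13,FM}, and recent extensions beyond toric geometry proceed by reduction from a dimer system \cite{KLLS}. These constructions start from a Kasteleyn or Lax matrix, and no such matrix is known for a general affine $\boxtimes$ affine quiver.

Our starting point is instead the theorem of Williams \cite{W14} that the Hamiltonians of the open relativistic Toda system are cluster characters. There, sums over nonintersecting paths are identified with sums over the submodules of a representation. Their conservation reflects the periodicity of this representation, and each of them is governed by its leading term. We turn this description into a definition which makes sense when there are no paths to count. A formal arc in the spectrum of the center of a 3-Calabi-Yau algebra determines a module, and we sum over the lattices in this module up to rescaling. We show that these sums are conserved, and that Calabi-Yau duality controls their Poisson brackets.

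Two further ingredients are needed to reach every quiver in the conjecture. The first is the algebra. In Theorem \ref{thm:mckay} we show that each affine $\boxtimes$ affine pair describes the action of the two standard representations of a finite subgroup of $SL_2\times SL_2$ on a class of its projective representations. The proof does not use the classification of \cite{GP}. Projective representations cannot be avoided (Example \ref{ex:E6}), and this creates the second difficulty. The algebra is then a twisted noncommutative crepant resolution, to which the McKay correspondence of \cite{BKR,VdB} does not apply. Its moduli spaces can contain strictly semistable modules for every stability condition, and the leading coefficient of a lattice sum, being an Euler characteristic, could a priori vanish. We prove that it is positive for arcs which cross a compact divisor of the moduli space at a general point, and that these arcs suffice.

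Several of our arguments adapt known ones. The Grassmannian fibrations in Proposition \ref{prop:conserved} are those used in \cite{DWZ} to mutate $F$-polynomials. The comparison of extensions in two orders in Proposition \ref{prop:bracket} is in the spirit of \cite{CK}, and the depth argument in Lemma \ref{lem:support} is modeled on \cite{BKR}. The relation between submodules and perfect matchings in the toric case goes back to \cite{MR}, and the description of module categories in Theorem \ref{thm:mckay} to \cite{Ost,EO}.

\section{Affine Bigraphs and Projective Representations}

\subsection{The $Y$-System of an Affine Bigraph}\label{sec:Y}

In this section we fix our conventions and say what integrability means.

\begin{defn}
An affine bigraph is a finite set $I=I_0\sqcup I_1$ together with commuting symmetric matrices $\Ga,\De\in\BZ_{\ge0}^{I\times I}$ with the following properties. Viewed as graphs, both are bipartite with parts $I_0$, $I_1$, they have no edge in common, their union is connected, and each of their components is an affine $ADE$ diagram.
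\end{defn}

These are the affine $\boxtimes$ affine quivers of \cite{GP}. By Perron-Frobenius there is a unique primitive positive vector $\de\in N=\BZ^I$ with $\Ga\de=\De\de=2\de$. Reading the index of $I_t$ modulo 2, the $Y$-system is
\[
Y_j(t+1)Y_j(t-1)=\prod_{i\in I_t}(1+Y_i(t))^{\Ga_{ij}}(1+Y_i(t)^{-1})^{-\De_{ij}}\qquad(j\notin I_t).
\]
At time $t$ we use the coordinates $y_i=Y_i(t)$ for $i\in I_t$ and $y_j=Y_j(t-1)^{-1}$ for $j\notin I_t$. One step is then the cluster transformation
\begin{equation}\label{eq:step}
y_i'=y_i^{-1},\qquad y_j'=y_j\prod_{i\in I_t}y_i^{\De_{ij}}(1+y_i)^{\Ga_{ij}-\De_{ij}}.
\end{equation}
Two steps, starting at $t=0$, give a birational automorphism $\varphi$ of $\Hom(N,\BC^*)$. It preserves the bracket $\{y^e,y^f\}=\langle e,f\rangle y^{e+f}$, where the skew form is given by $\langle e_i,e_j\rangle=\Ga_{ij}-\De_{ij}$ for $i\in I_0$, $j\in I_1$. The radical of this form is $N_0=\ker(\Ga-\De)$, and we write $2g=\rank(\Ga-\De)$.

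On the exponents of the Casimirs $y^e$, $e\in N_0$, the map $\varphi$ acts as a bipartite Coxeter element of $\De$. It fixes $q=y^\de$, and it multiplies $\prod_{i\in I_0}y_i^{\de_i}$ by $q^{\pm2}$. The remaining eigenvalues of $\De$ on $N_0$ have the form $2\cos r\pi$ with $r\in\BQ\smallsetminus\BZ$. Hence a power of $\varphi$ preserves every symplectic leaf of the Poisson subtorus
\[
\CX=\{q=1\}.
\]

\begin{defn}
The $Y$-system is Liouville integrable if there are $g$ rational functions on $\CX$ which are $\varphi$-invariant, Poisson commute, and are algebraically independent over the field of Casimirs.
\end{defn}

\subsection{Bindings of McKay Graphs}

In this section we describe the blocks of $\De$ between two components of $\Ga$.

Let $U=\BC^2$. The McKay correspondence identifies each component $K$ of $\Ga$ with the set of irreducible representations of a finite group $G_K\subset SL(U)$ containing $-1$, so that $\Ga$ becomes multiplication by $U$ on the representation ring $R(G_K)$. Let $\BT\subset SL(U)$ be the diagonal torus and fix $w\in N(\BT)\smallsetminus\BT$. Let $V_k$ be the representation of $N(\BT)$ induced from the $k$th character of $\BT$, so that $V_0=1+\sg$, $V_1=U$, and $UV_k=V_{k+1}+V_{k-1}$. The binary dihedral group $BD_{4m}$ has irreducibles $1,\sg,V_1,\dots,V_{m-1}$ and the two summands $\tau_\pm$ of $V_m$. The linear characters of the exceptional groups are $1,\om,\om^2$ for $2T$, $1,\nu$ for $2O$, and $1$ for $2I$. We use the following facts from the character tables.
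\begin{itemize}
\item[(F1)] $R(G)_\BQ$ is generated over $\BQ[U]$ by the linear characters.
\item[(F2)] For $2T$ we have $\om+\om^2=\Sym^4U-\Sym^2U$, and an element of $2O$ exchanges $\om$ and $\om^2$. For $2O$ we have $\nu U\in\BQ[U]$ and $\nu\Sym^2U\subset\Sym^4U$. For $BD_{12}$ we have $\Sym^2U\not\subset\Sym^4U$. An element of $\BT$ normalizes $BD_{4m}$ and exchanges $\tau_\pm$.
\item[(F3)] If $x,x'$ are irreducible of dimension 2 and $Ux=Ux'$, then $x=x'$.
\end{itemize}

A binding is a nonzero block $D:R(G')\to R(G)$ of $\De$, where $G=G_K$ and $G'=G_{K'}$; we allow $K=K'$. It has nonnegative entries and commutes with $U$. Therefore $D$ and its transpose multiply dimensions by positive integers $a$ and $b$, with $a|G'|=b|G|$. Since $\De$ has norm 2 we have $ab\le4$, with equality only if $I=K\cup K'$. We also note:
\begin{itemize}
\item[(F4)] The character of $D(\rho)$ vanishes at every element whose order does not occur in $G'$.
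\end{itemize}
Indeed, $D(\rho)$ is killed by the minimal polynomial of $U\in R(G')$.

\begin{lemma}\label{lem:one}
If $a=1$, then after conjugating $G$ in $SL(U)$ we have $G\subset G'$ and $D=\psi\otimes\Res$ for a linear character $\psi$.
\end{lemma}

\begin{proof}
We may assume $D(1)=1$. By (F1) it suffices to find an embedding for which $D$ and $\Res$ agree on linear characters.

Suppose $G'$ is cyclic, with $U=\xi+\xi^{-1}$. Then $U=D(\xi)+D(\xi^{-1})$ is reducible on $G$, and by induction $D(\xi^k)=D(\xi)^k$. This gives the embedding.

Suppose $G'=BD_{4m}$. The character $\sigma=D(\sg)$ satisfies $\sigma U=U$. If $\sigma\ne1$, an isomorphism $\sigma U\cong U$ is a traceless matrix whose centralizer is a torus normalized by $G$, and we conjugate this torus to $\BT$. If $\sigma=1$, then $U^2-2=D(V_2)$ is effective, so we may conjugate $G$ into $\BT$. In both cases $G\subset N(\BT)$ and $\sigma=\sg$, whence $D(V_k)=V_k$ for all $k$. The relation $V_{m+1}=V_{m-1}$ now holds on $G$, so $|G\cap\BT|$ divides $2m$, and $G\subset G'$ after conjugating by $\BT$. Finally $D(\tau_+)+D(\tau_-)=\tau_++\tau_-$, and we conclude by (F2).

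Suppose $G'$ is exceptional. We have $|G|=|G'|/b$ with $b\le4$, and by (F4) all orders of elements of $G$ occur in $G'$. For $G'=2I$ this forces $G=2I$. For $G'=2T$ it leaves $2T$, $BD_8$, $\BZ/6$ and $BD_{12}$. By (F2) the last is impossible, and for the others $D(\om)+D(\om^2)=\om+\om^2$, which suffices. For $G'=2O$ it leaves the subgroups $2O$, $2T$, $BD_{16}$ and $BD_{12}$. Here $D(\nu)U=\nu U$, so either $D(\nu)=\nu$, or $G$ is binary dihedral and $D(\nu)=\nu\,\sg$. For $BD_{16}$ the two possibilities are $\tau_\pm$, and they correspond to two embeddings. For $BD_{12}$ the second is $D(\nu)=1$, which would give $\Sym^2U\subset\Sym^4U$.
\end{proof}

\begin{lemma}\label{lem:two}
Suppose $a=b=2$. Up to transposition and conjugation we have the following.
\begin{enumerate}
\item If $G$ and $G'$ are cyclic, $D$ is a sum of two rotations or reflections of the cycle. If also $K=K'$, these can be taken to be two mutually inverse rotations or two involutions.
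\item If only $G'$ is cyclic, then $G$ is binary dihedral, $F=G\cap\BT$ has index 2 in $G$ and $G'$, and $D=\Ind_F^G(\psi\otimes\Res)$ for a linear character $\psi$.
\item If neither group is cyclic and no component of $\De$ is a cycle, then $G=G'$ and $D$ is multiplication by an irreducible $x$ of dimension 2. If also $K=K'$, this holds without conjugation, and $\det x=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The entries $D_{jk}$ form a doubly periodic solution of the discrete wave equation. On each parity class of $j+k$ we can therefore write $D_{jk}=f(j-k)+h(j+k)$ with $f,h$ periodic. Normalizing $\min f=0$ makes $f$ and $h$ unique and nonnegative. If $D$ is symmetric then $f$ is even.

(2) Put $x_k=D(\xi^k)$. Some $x_k$ contains the trivial representation, and after twisting we may assume $x_0=1+\sigma$. Then $x_1+x_{-1}=U+\sigma U$, so we may assume $x_1=U$. Since $x_2=U^2-1-\sigma$ is effective, $G$ is binary dihedral with $\sigma=\sg$. Hence $x_k=V_k$ for all $k$.

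(3) The vector $\de$ takes its minimum at the linear characters of $G$ and $G'$. In a diagram of type $\wh D$ or $\wh E$, a vertex of minimal label has a single neighbor, of twice that label. Hence $D$ and $D^T$ take linear characters to irreducibles of dimension 2.

If $G\not\cong G'$, we may assume that $G$ is exceptional and $G'=BD_{4m}$ with $m=6,12$ or $30$. Let $u$ generate $G'\cap\BT$ and let $\psi$ be a linear character of $G$. By (F4), $D^T(\psi)$ vanishes at $u$, so it equals $V_{m/2}$. This does not vanish at $u^2$, so $m=6$ and $G=2T$. But then the 4-dimensional representation $D(V_3)$ contains each of the three linear characters exactly once, which is impossible.

So $G=G'$. Put $x=D(1)$. By (F1) it suffices to check that $D(\psi)=x\psi$ for linear $\psi$. For $\psi=\nu$ and $\psi=\sg$ this follows from $\psi U\in\BQ[U]$ and (F3). For $\tau_\pm$ it follows because $D(\tau_+)+D(\tau_-)=xV_m$ is twice an irreducible. For $2T$ it follows from (F2), possibly after exchanging $\om$ and $\om^2$.

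Finally let $K=K'$, so that $-1$ acts on $x$ by $-1$. If $G\ne2T$ this implies $\det x=1$. If $G=2T$ then $x=\om^jU$, and the symmetric map $D$ satisfies either $D(\psi)=\psi U$ or $D(\psi)=\om^j\psi^{-1}U$ for all linear $\psi$. In both cases $\Ga$ and $\De$ would share an edge.
\end{proof}

\subsection{Affine Bigraphs are Twisted McKay Graphs}

In this section we assemble the bindings into a group. Let $W=\BC^2$ and $\ep=(-1,-1)\in SL(U)\times SL(W)$. Given a central extension $\wh G$ of a finite group $G$ by $\BC^*$, a twisted representation of $G$ is a representation of $\wh G$ on which $\BC^*$ acts by scalar multiplication.

\begin{thm}\label{thm:mckay}
For every affine bigraph there are a finite group $G\subset SL(U)\times SL(W)$ containing $\ep$, a central extension $\wh G$, and a labeling $\{\rho_i\}_{i\in I}$ of the irreducible twisted representations, such that
\[
U\otimes\rho_i\cong\bigoplus_j\rho_j^{\oplus\Ga_{ij}},\qquad W\otimes\rho_i\cong\bigoplus_j\rho_j^{\oplus\De_{ij}}.
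\]
Moreover $\ep$ has a central lift to $\wh G$ which acts on $\rho_i$ by $(-1)^t$ for $i\in I_t$.
\end{thm}

\begin{proof}
If a binding with $a=b=2$ joins noncyclic groups and $\De$ has a component which is a cycle, we first exchange $\Ga$ and $\De$. After this, Lemmas \ref{lem:one} and \ref{lem:two} apply to every binding or its transpose. Thus each binding is a sum of at most two maps
\begin{equation}\label{eq:simple}
\rho\mapsto\Ind_F^{G_K}(x\otimes\Res\rho^n),\qquad F\subset G_K\cap nG_{K'}n^{-1},\quad n\in SL(U),
\end{equation}
where $\rho^n$ is the conjugate of $\rho$ by $n$.

\emph{Step 1: self-bindings.} A binding of $K$ to itself exchanges $I_0$ and $I_1$. By the lemmas it is either multiplication by a 2-dimensional $x$ with $\det x=1$, or a sum of one or two involutions $\rho\mapsto\psi\otimes\rho^n$ with $\psi(-1)=-1$. For such an involution we may choose $n$ with
\begin{equation}\label{eq:n}
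n\notin G_K,\qquad n^2=-1.
\end{equation}
Indeed, the existence of $\psi$ forces $G_K$ to be cyclic or $BD_{4m}$ with $m$ odd. In the cyclic case we take $n=w$ for a reflection. For a half-turn we have $|G_K|\equiv2$ mod 4, and we take $n\in\BT$ of order 4. In the binary dihedral case $n\notin G_K$ because $\tau_\pm^2=\sg$, and the coset $nG_K$ meets $N(\BT)\smallsetminus\BT$.

\emph{Step 2: a finite group.} We claim that the $G_K$ and the elements $n$ can be chosen in a finite group $G_1\subset SL(U)$. This is clear if there is a binding with $a=b=2$. Otherwise consider the graph whose vertices are the components $K$ and whose edges are the bindings, weighted by $\sqrt{ab}$. It has norm 2. Conjugate the groups so that $n=1$ along a spanning tree, and call an edge special if it is a loop or has $ab>1$.

Suppose first that the graph is a tree, apart from loops, and has at most one special edge. Then either the groups are nested, or they are all equal and normalized by a single $n$ with $n^2=-1$. In the remaining cases, note that a cycle has norm at least 2, and so does a path joining two special edges. Hence the graph is a cycle without special edges, or a path with a loop or an edge with $ab=2$ at each end. All groups other than those at the ends then equal one group $G_0$. Each end group lies in $G_0$ or contains it with index 2, and each $n$ normalizes $G_0$. If $G_0$ is not cyclic, its normalizer is finite. If $G_0\subset\BT$, we may conjugate the end groups by the centralizer of $G_0$ and multiply each $n$ by an element of this centralizer. We can so arrange, compatibly with Step 1, that everything lies in the group generated by $w$ and a finite subgroup of $\BT$.

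\emph{Step 3: an action of $\Rep SL(W)$.} Let $\Omega=\bigsqcup_KG_1/G_K$ and let $\CC$ be the category of $G_1$-equivariant vector bundles on $\Omega$. Its simple objects are indexed by $I$, and tensoring with $U$ acts by $\Ga$. The map \eqref{eq:simple} is convolution with the pushforward of $G_1\times_Fx$ along
\[
G_1/F\to\Omega\times\Omega,\qquad hF\mapsto(hG_K,hnG_{K'}).
\]
We use the dual bundles for the transposed bindings. This realizes $\De$ as convolution with an equivariant bundle $\CF$ on $\Omega\times\Omega$.

There is a $G_1$-invariant perfect pairing $\CF_{pp'}\times\CF_{p'p}\to\BC$ with $(v,v')=-(v',v)$. For $K\ne K'$ it is evaluation, with a sign on one of the two orders. For a self-binding $x$ it is the symplectic form of $x$. For an involution we identify the fiber $\psi$ with $\BC$ and put $(v,nv')=vv'$. This is $G_K$-invariant because $\psi^n=\psi^{-1}$, and it is skew by \eqref{eq:n}, because $\psi(n^2)=-1$.

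The group $G_1$ permutes the components of the graph $(\Omega,\dim\CF)$ transitively. Passing to one component and its stabilizer, we may assume this graph is connected. The ranks $c_p$ of the bundle of class $\de$ satisfy $\sum_{p'}c_{p'}\dim\CF_{pp'}=2c_p$. So $(\Omega,\dim\CF)$ is the McKay graph of a finite group $G_2\subset SL(W)$.

Rescaled by $(c_{p'}/c_p)^{1/2}$, the pairing makes $\CF$ a self-dual functor with loop value $-2$. By the Temperley-Lieb presentation of $\Rep SL(W)$, it defines an action of this category on vector bundles over $\Omega$ in which $W$ acts by $\CF$ \cite[\S2]{EO}. The action is $G_1$-equivariant. The action of $\Rep SL(W)$ on $\Rep G_2$ arises in the same way from a skew pairing on spaces of the same dimensions, and any two such pairings are isomorphic. So the two module categories are equivalent.

\emph{Step 4: the group $G$.} Choose a simple object of $\CC$ in $I_0$, and view its underlying bundle as an object $E$ of $\Rep G_2$. Its internal endomorphism algebra is
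\[
A=(\CO(SL(W))\otimes\End E)^{G_2},
\]
an Azumaya algebra on $SL(W)/G_2$. The category $\Rep G_2$ is that of finitely generated $SL(W)$-equivariant $A$-modules. By Step 3, $G_1$ acts on $A$ commuting with $SL(W)$, and $\CC$ is the category of $G_1\times SL(W)$-equivariant $A$-modules.

Let $G\subset G_1\times SL(W)$ be the stabilizer of a point of $SL(W)/G_2$. It is finite and acts on the fiber $\End E$, which defines $\wh G$. Taking fibers identifies $\CC$ with twisted representations of $G$, compatibly with tensoring by $U$ and $W$. Finally, a representation of $G_1\times SL(W)$ on which $\ep=-1$ exchanges $I_0$ and $I_1$, so it does not occur in $A$. Hence $\ep$ acts trivially on $A$. It therefore lies in $G$, and its lift acting trivially on $E$ has the stated properties.
\end{proof}

\begin{example}\label{ex:E6}
Let $G=2T\times2T$, twisted by the nontrivial class pulled back from $\BZ/3\times\BZ/3$. The bigraph has 17 vertices, and both $\Ga$ and $\De$ are $\wh D_4\sqcup\wh D_4\sqcup\wh E_6$. One finds that $\sum\de_i^2=64$ and that some $\de_i$ equals 3. A group of order 64 has no irreducible representation of dimension 3, so this bigraph does not come from the linear representations of any group.
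\end{example}

\section{$Y$-Systems and Lattices}

\subsection{Arcs and Their Lattices}

In this section we define the functions from which the Hamiltonians will be built. We fix $G$ and $\wh G$ as in Theorem \ref{thm:mckay}. The vector $\al=(\dim\rho_i)_{i\in I}$ is a multiple of $\de$.

Grade $B=\Sym(U\oplus W)$ by $\deg U=1$ and $\deg W=-1$, so that $\Spec B_0$ is the conifold. Let $R=B_0^G$ and $X=\Spec R$, with vertex $o$. Let $X^\circ\subset X$ be the image of the smooth points of the conifold at which $G/\ep$ acts freely.

Let $\CP$ be the category whose objects are pairs $(\rho,j)$, with $j\in\BZ$ and $\rho$ a twisted representation on which $\ep=(-1)^j$. The morphisms from $(\rho,j)$ to $(\rho',j')$ are $(B_{j'-j}\otimes\Hom(\rho,\rho'))^G$. We call $j$ the level. Multiplication by $U$ and by $W$ gives Koszul complexes
\begin{equation}\label{eq:koszul}
(\rho,j)\to(\rho\otimes U,j+1)\to(\rho,j+2),\qquad(\rho,j+2)\to(\rho\otimes W,j+1)\to(\rho,j).
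\end{equation}
Let $\La_t$ be the algebra of morphisms among the objects $(\rho_i,j)$ with $j\in\{t,t+1\}$. Then $\La_t=\La_{t+2}$, and we put $\La=\La_0$. This is a 3-Calabi-Yau algebra, Azumaya over $X^\circ$, and its Euler form on modules supported at $o$ is $-\langle\,,\rangle$ (Appendix \ref{app}).

Let $\CO=\BC[[s]]$ and $\BK=\BC((s))$, and let hats on $R$ and $\La_t$ denote completion at $o$. An arc is a local homomorphism $\ga:\wh R\to\CO$ whose generic point lies in $X^\circ$ and whose image has finite codimension in $\CO$. Choose a $\overline\BK$-point of $\Spec B$ above $\ga$. Evaluation at this point is a functor $(\rho,j)\mapsto\rho\otimes\overline\BK$ on $\CP$. Since $\BK$ has trivial Brauer group, this functor has a $\BK$-form $V$, unique up to isomorphism. Its restriction $V_t$ to $\La_t$ has dimension vector $\al$ over $\BK$, and $\La_t\otimes_R\BK=\End_\BK V_t$.

Call a subspace $\ell\subset V(\rho,j)$ bounded if it lies between two $\CO$-lattices. For an $\CO$-lattice, let $\deg\ell\in\BQ$ be minus the valuation of the determinant of a basis of $\ell$, computed in a basis of $\rho$. Extend this to bounded subspaces by $\deg\ell-\deg\ell'=\dim\ell/\ell'$. The functor $V$ takes each complex \eqref{eq:koszul} to a short exact sequence with constant determinant. Hence for a bounded subspace $\ell$ of its middle term,
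\begin{equation}\label{eq:additive}
\deg\ell=\deg(\ell\cap\text{first term})+\deg(\text{image of $\ell$ in the last term}).
\end{equation}

A lattice is a bounded $\La_t$-submodule $L\subset V_t$; it need not be an $\CO$-module. We put $d(L)=(\deg L_i)_{i\in I}\in N_\BQ$, so that $d(s^{-1}L)=d(L)+\al$.

Fix an $\CO$-stable lattice $L_0$. Since $\ga(\wh R)$ contains a power of $s\CO$, the image of $\wh\La_t$ contains $s^c\End_\CO L_0$ for some $c$. So every lattice contained in $L_0$ but not in $sL_0$ contains $s^cL_0$. These lattices form a variety $\CL$, which is a fundamental domain for the action of $s^\BZ$. Sums over $\CL$ will denote integrals with respect to the Euler characteristic.

\begin{defn}
The lattice sum of $\ga$ at time $t$ is
\[
H^t_\ga=\sum_{L\in\CL}y^{d(L)}\in\BZ[N_\BQ/\BQ\de].
\]
We write $H_\ga=H^0_\ga$.
\end{defn}

Any other constructible fundamental domain gives the same sum. Up to a monomial, $H_\ga$ is the difference of the $F$-polynomials of $L_0/s^cL_0$ and $sL_0/s^cL_0$. Its exponents lie in a single coset of $N/\BZ\de$. Thus it is a function on the positive real points of $\CX$, and some power of it is a Laurent polynomial on $\CX$.

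\begin{example}
Let $G=\{\pm1\}\times\{\pm1\}$, so that the quiver is a 4-cycle with double arrows, and let $\ga$ be a general line through $o$. Then $V_0=\BC((u))$ with $u^4=s$, the arrows act by multiples of $u$, and the lattices are the $u^k\BC[[u]]$. Numbering the vertices against the arrows,
\[
H_\ga=y^{d}(1+y_1+y_1y_2+y_1y_2y_3).
\]
This is the Hamiltonian of the two-particle periodic relativistic Toda chain.
\end{example}

\subsection{Lattice Sums are Conserved}

In this section we compute how the lattice sums behave under the dynamics and under the bracket.

\begin{prop}\label{prop:conserved}
Under \eqref{eq:step} we have $H^{t+1}_\ga(y')=H^t_\ga(y)$. Moreover $H^{t+2}_\ga=H^t_\ga$, so $H_\ga$ is $\varphi$-invariant.
\end{prop}

\begin{proof}
The algebras $\La_t$ and $\La_{t+1}$ share the objects of level $t+1$. Fix a lattice $L^\circ$ for these objects, with degrees $d_j$. For $i\in I_t$, let $L_i^-\subset L_i^+\subset V(\rho_i,t)$ be the image of $L^\circ(\rho_i\otimes W)$ and the preimage of $L^\circ(\rho_i\otimes U)$.

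We have $B_{-1}=B_0W$, $B_1=UB_0$, and $B_0=\BC+B_{-1}B_1$. So the extensions of $L^\circ$ to a $\La_t$-lattice correspond to arbitrary choices of subspaces $L_i^-\subset L_i\subset L_i^+$. If $a_i=\deg L_i^-$ and $b_i=\deg L_i^+$, the contribution of this product of Grassmannians to $H^t_\ga$ is
\[
\prod_{j\notin I_t}y_j^{d_j}\prod_{i\in I_t}y_i^{a_i}(1+y_i)^{b_i-a_i}.
\]
The contribution of $L^\circ$ to $H^{t+1}_\ga$ has the same form, where now $a_i'$ and $b_i'$ are the degrees of the image of $L^\circ(\rho_i\otimes U)$ and the preimage of $L^\circ(\rho_i\otimes W)$ in $V(\rho_i,t+2)$. By \eqref{eq:additive} we have $a_i'+b_i=(\Ga d)_i$ and $a_i+b_i'=(\De d)_i$. Hence
\[
(y_i')^{a_i'}(1+y_i')^{b_i'-a_i'}=y_i^{a_i}(1+y_i)^{b_i-a_i}\cdot y_i^{-(\De d)_i}(1+y_i)^{(\De d-\Ga d)_i}.
\]
The extra factors cancel against those in $\prod_j(y'_j)^{d_j}$. Summing over a fundamental domain for $L^\circ$ proves the first claim.

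The modules $V_t$ and $V_{t+2}$ are isomorphic. Over $\overline\BK$ an isomorphism between them is a scalar, so it changes each $d(L)$ by a multiple of $\al$. This proves the second claim.
\end{proof}

From now on $t=0$. Splicing the complexes \eqref{eq:koszul} and applying $L$ computes $\RHom_\La(T,L)$ for $T$ simple. By \eqref{eq:additive}, the Euler characteristic of this complex is the alternating sum of the degrees of its terms. Thus for every finite-dimensional module $T$ supported at $o$,
\begin{equation}\label{eq:euler}
\chi(T,L)=-\chi(L,T)=-\langle[T],d(L)\rangle.
\end{equation}

\begin{prop}\label{prop:bracket}
If $\ga$ and $\ga'$ have different kernels, then $\{H_\ga,H_{\ga'}\}=\kappa H_\ga H_{\ga'}$ for some $\kappa\in\BQ$.
\end{prop}

\begin{proof}
Write $V$, $V'$ for the two $\La$-modules. By \eqref{eq:euler}, the number $\kappa=\chi(L,L')+\langle d(L),d(L')\rangle$ does not depend on the lattices $L\subset V$ and $L'\subset V'$. So it suffices to prove
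\begin{equation}\label{eq:vanish}
\sum_{(L,L')\in\CL\times\CL'}\chi(L,L')\,y^{d(L)+d(L')}=0.
\end{equation}

Choose $f\in\ker\ga'\smallsetminus\ker\ga$. It kills $L'$ and is invertible on $V$. Hence $\Ext^\bullet(L',V)=0$, and $\Hom(L',V/L)=\Ext^1(L',L)$. Consider the set of bounded submodules $M\subset V\oplus V'$, with its two maps to pairs of lattices
\[
p_1(M)=(M\cap V,\ \mathrm{pr}_{V'}M),\qquad p_2(M)=(\mathrm{pr}_VM,\ M\cap V').
\]
Both pairs have the same value of $d(L)+d(L')$. The fiber of $p_1$ over $(L,L')$ is $\Hom(L',V/L)=\Ext^1(L',L)$, and that of $p_2$ is $\Ext^1(L,L')$.

The group $\BZ^2$ acts freely on this set by rescaling the summands, and each $p_k^{-1}(\CL\times\CL')$ is a fundamental domain. Every map $L'\to V/L$ lands in $f^{-1}L/L$, and similarly in the other order. So each domain is a constructible subset of a Grassmannian, and is a vector bundle over each stratum of a stratification of $\CL\times\CL'$. Finitely many translates of either domain cover the other. Hence their parts with a given value $v$ of $d(L)+d(L')$ modulo $\de$ have the same class in the Grothendieck ring of varieties.

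Let $P_{ab}(u)$ be the virtual Poincar\'e polynomial of the locus in $\CL\times\CL'$ with this value $v$ and with $\dim\Ext^1(L',L)=a$, $\dim\Ext^1(L,L')=b$. We have shown that $\sum_{a,b}P_{ab}(u)(u^{2a}-u^{2b})=0$. Differentiating at $u=1$, where $P_{ab}$ specializes to the Euler characteristic, gives $\sum_{a,b}P_{ab}(1)(a-b)=0$. There are no maps between $L$ and $L'$ in either direction, so Calabi-Yau duality gives $a-b=\chi(L,L')$. This proves \eqref{eq:vanish}.
\end{proof}

\section{Leading Terms and Integrability}

\subsection{Semistable Modules along a Divisor}\label{sec:moduli}

In this section we find arcs whose lattice sums have a leading term that we can control.

Let $\theta:N\to\BZ$ be linear with $\theta(\de)=0$. A module $E$ is semistable if $\theta(E)=0$ and $\theta\le0$ on its submodules. It is stable if in addition $\theta<0$ on its nonzero proper submodules. We assume $\theta$ is generic, meaning that $\theta(e)\ne0$ whenever $0\le e\le\al$ and $e\notin\BQ\de$.

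In the variety of $\La$-modules of dimension $\al$, take the closure of the simple modules over $X^\circ$. Let $\CR$ be the semistable part of its normalization, and let $\CE$ be the tautological module on $\CR$. The quotient $Z=\CR/\!\!/GL_\al$ is a normal threefold. It has a projective morphism $\pi:Z\to X$ which is an isomorphism over $X^\circ$ \cite{King}. Each point $z$ of $Z$ determines a direct sum $E_z$ of stable modules, defined over the algebraic closure of its residue field, and the assignment $z\mapsto E_z$ is finite-to-one. We say that the stable summands of $E_z$ occur at $z$. By genericity, their classes lie in $\BQ\de$. A compact divisor is a prime divisor of $Z$ contained in $\pi^{-1}(o)$.

Let $\CA$ be the sheaf of $GL_\al$-invariant sections of $\End\CE$. It is a torsion-free coherent $\CO_Z$-algebra which receives a map from $\La$ and equals $\La$ over $X^\circ$. Its simple modules at $z$ are the modules which occur at $z$. Indeed, by reductivity, restriction to the closed orbit over $z$ maps $\CA_z$ onto $\prod_S\End_\BC S$, the product over these modules. By Cayley-Hamilton the kernel is nilpotent modulo the maximal ideal of $z$.

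Call a coherent left $\CA$-module $\CM$ full if it is reflexive over $\CO_Z$ and has the same rank as $\CA$. For a finite-dimensional $\La$-module $S$, the complex of sheaves $\RHom_\La(S,\CM)$ has terms in degrees $0$ to $3$, and its top cohomology is $S^*\otimes_\La\CM$.

\begin{lemma}\label{lem:support}
Let $S$ occur at a closed point of $\pi^{-1}(o)$, let $\CM$ be full, and put $\CF=\RHom_\La(S,\CM)$. Then $\chi(Z,\CF)=-\dim S$. If $S$ does not occur at the generic point of any compact divisor, then $\CF$ is supported on the locus where $S$ occurs.
\end{lemma}

\begin{proof}
We have $\chi(Z,\CF)=\chi(S,R\Ga(Z,\CM))$. The function $\chi(-,R\Ga(Z,\CM))$ is additive and constant in families of modules. A simple module $E$ over $X^\circ$ degenerates to a module of class $\al$ supported at $o$, and on $E$ this function takes the value $-\dim E$. The first claim follows because $[S]\in\BQ\al$.

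The cohomology of $\CF$ is supported on $\pi^{-1}(o)$. If $S$ does not occur at $z$, then $\Hom(S,T)=0=S^*\otimes_\La T$ for every $\CA_z$-module $T$ of finite length.

Let $\eta$ be the generic point of a compact divisor. Then $\CF_\eta$ is a complex of free modules over a discrete valuation ring, whose reduction has cohomology only in degrees 1 and 2. As it is generically exact, it has cohomology only in degree 2. Twisting $\CM$ by the $m$th power of an ample line bundle does not change $\chi(Z,\CF)$. But if some $\CF_\eta$ were nonzero, $\chi(Z,\CF)$ would grow like a positive multiple of $m^2$. So the support of $\CF$ has codimension at least 2.

Suppose $S$ does not occur at a generic point $z$ of this support. Then $\CF_z=\RHom_\La(S,R\Ga_z\CM)$, where $R\Ga_z$ is local cohomology. By reflexivity $H^k_z(\CM)=0$ for $k<2$. Hence $H^k(\CF_z)=0$ for $k<2$, and $H^2(\CF_z)=\Hom(S,H^2_z(\CM))=0$. Also $H^3(\CF_z)=0$ by Nakayama's lemma. This is a contradiction.
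\end{proof}

\begin{prop}\label{prop:leading}
Let $D$ be a compact divisor, and let $\ga_D$ be the image in $X$ of a general smooth arc crossing $D$ transversally at a general point. Then
\[
H_{\ga_D}=c_D\,y^{d_D}+(\text{terms with smaller $\theta$}),\qquad c_D>0.
\]
Here $d_D=d(L_0)$ for an $\CO$-stable lattice $L_0$ such that $L_0/sL_0$ is semistable.
\end{prop}

\begin{proof}
Let $\eta$ be the generic point of $D$, and let $S_1,\dots,S_m$ be the modules occurring at $\eta$. Let $\Sigma_k$ be the closure of $S_k$ in the moduli space of stable modules. It has dimension at most 2. Every left ideal of finite colength in $\CA_\eta$ is the stalk of a full sheaf.

\emph{Step 1: some $\Sigma_k$ is a surface.} Join $S_k$ and $S_l$ if there is a nonsplit extension between them. The resulting graph is connected. Otherwise, over a complete discrete valuation ring dominating $\CO_{Z,\eta}$, a semistable lattice in the generic simple module would split modulo every power of the maximal ideal, and hence would split.

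Suppose no $\Sigma_k$ is a surface. As $E_z$ varies in a 2-dimensional family along $D$, there are then joined modules $S_k$, $S_l$ such that $\Sigma_k$ is a curve and $(S_k,S_l)$ is the generic point of $\Sigma_k\times\Sigma_l$. By semicontinuity and duality, $\RHom(S,S_l)\ne0$ for a general closed point $S\in\Sigma_k$. On the other hand, Lemma \ref{lem:support} gives $\RHom(S,\CM_\eta)=0$ for every full $\CM$. Each simple $\CA_\eta$-module is a quotient of two such stalks, so $\RHom(S,S_l)=0$. This is a contradiction.

\emph{Step 2: the tops of full sheaves.} Let $S$ be a general point of a surface $\Sigma_k$, and let $\CM$ be full. Then $S$ occurs at finitely many points, and each is a general point of a compact divisor. There $Z$ is smooth and $\CM$ is locally free. By Lemma \ref{lem:support}, $\RHom_\La(S,\CM)$ is supported at these points, so by depth it is concentrated in degree 3. Therefore
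\[
\sum_z\dim S^*\otimes_\La\CM_z=\dim S.
\]
Take for $\CM$ the reflexive hull of $\CA$, which agrees with $\CA$ at these points. Then each term surjects onto $S^*$. Hence $S$ occurs at just one point $z\in D$, and
\begin{equation}\label{eq:top}
S^*\otimes_\La\CA_z=S^*,\qquad\dim S^*\otimes_{\CA_z}\CM_z=\dim S.
\end{equation}
The second equation holds for any given full $\CM$ once $S$ is general enough.

\emph{Step 3: $\CA$ is hereditary along $D$.} Suppose some $\Sigma_l$ is not a surface. In the completion of $\CA_\eta$, lift the idempotent of the corresponding simple factors. It generates a two-sided ideal $J$ with $J^2=J$. This ideal has finite colength, because $\CA$ is generically simple. Let $\CM$ be the corresponding full sheaf. Then $S^*\CM_z=0$ and $\CM_z^2=\CM_z$, so $S^*\otimes_{\CA_z}\CM_z=0$. This contradicts \eqref{eq:top}.

So \eqref{eq:top} holds for every module occurring at a general point $z\in D$. Apply it to the full sheaf $\CM$ corresponding to the radical of $\CA_\eta$. It shows that $\CM_z$ has the same top as $\CA_z$. So $\CM_z$ is cyclic, and by comparing ranks it is free. Restricting to a transversal arc through $z$, we obtain an $\CO$-order $\CA_\ga\subset\End_\BK V_0$ whose radical is free. Thus $\CA_\ga$ is hereditary, and its lattices in $V_0$ form a chain \cite[\S39]{Rei}. They fall into $c_D>0$ orbits under $s^\BZ$. They all have the same class modulo $\de$, since the simple $\CA_\ga$-modules occur at $z$.

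\emph{Step 4: the leading term.} Let $L_0$ be an $\CA_\ga$-lattice and let $L$ be any lattice. Choose $k$ with $s^kL_0\subset L\subset s^{-k}L_0$. The module $T=s^{-k}L_0/s^kL_0$ is semistable, so $\theta(d(L))\le\theta(d(L_0))$.

Suppose equality holds. Then $T'=s^{-k}L_0/L$ is semistable, and its stable factors occur at $z$. By \eqref{eq:top} and right exactness, $\dim T'^*\otimes_\La\CA_z\le\dim T'$. So the $\CA_z$-submodule of $T^*$ generated by $T'^*$ is $T'^*$ itself. This means that $L$ is an $\CA_\ga$-lattice. Hence the terms of maximal $\theta$ come exactly from the chain of Step 3.
\end{proof}

\subsection{The Span of the Leading Exponents}

In this section we show that there are enough compact divisors. Let $\CD\subset N_\BQ$ be the span of the radical $N_0$ and the vectors $d_D$. By a semistable family we mean a $\La\otimes\CO$-module $L$, free over $\CO$ and of dimension vector $\al$, with two properties. Its generic fiber lies over $X^\circ$, and its special fiber is semistable and supported at $o$.

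\begin{lemma}\label{lem:descent}
If $e\in\CD^\perp$, then $\chi(e,L)=0$ for every semistable family $L$.
\end{lemma}

\begin{proof}
Let $T$ be a simple module supported at $o$. The perfect complex $\RHom_\La(T,\CE)$ on $\CR$ is exact away from the fiber over $o$. So its determinant is the line bundle of an invariant Cartier divisor supported on that fiber \cite{KM}. The stabilizer of a closed orbit $\bigoplus S_k^{\oplus m_k}$ acts on the determinant by $\prod_k\det^{\chi(T,S_k)}$. This is trivial, because $[S_k]\in\BQ\de$. By Kempf's lemma (Appendix \ref{app}) the divisor descends to $Z$.

Extending linearly in $T$, we obtain a $\BQ$-Cartier divisor $D_e$ on $Z$ supported on $\pi^{-1}(o)$. For each semistable family $L$, the number $\chi(e,L)$ is the order of $D_e$ along the corresponding arc in $Z$. By \eqref{eq:euler}, the coefficient of a compact divisor $D$ in $D_e$ is $-\langle e,d_D\rangle=0$. Since $Z$ is normal, $D_e=0$.
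\end{proof}

\begin{prop}\label{prop:coisotropic}
There is a generic $\theta$ for which $\CD^\perp$ is isotropic. Equivalently, $\CD$ is coisotropic.
\end{prop}

\begin{proof}
Let $\widetilde X$ be the resolved conifold, with exceptional curve $\BP^1$. By Appendix \ref{app}, $N$ is the Grothendieck group of twisted $G/\ep$-equivariant sheaves on $\widetilde X$ supported on $\BP^1$. Sheaves of finite length are semistable for
\[
\theta_1(e)=\sum_{i\in I_0}\al_ie_i-\sum_{i\in I_1}\al_ie_i,
\]
and their submodules with $\theta_1=0$ are their subsheaves. Take $\theta=k\theta_1+\theta_2$, with $\theta_2$ generic and $k\gg0$. Then $\theta$ is generic, and a sheaf of class $\al$ is semistable as soon as $\theta\le0$ on its subsheaves.

The stabilizer $G_p\subset G/\ep$ of a point $p\in\BP^1$ acts linearly on a neighborhood $\BC\oplus\BC^2$ of $p$, with determinant 1. In particular it acts faithfully on the fiber $\BC^2$. Sheaves supported near the orbit of $p$ are induced from $G_p$, and $\theta$ restricts to a stability condition on them. Thus a family of twisted $G_p$-sheaves with semistable special fiber, and with generic fiber a general orbit, induces a semistable family for $\La$. Let $e\in\CD^\perp$. By Lemma \ref{lem:descent}, $\chi(e,L)=0$ for every such family $L$.

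\emph{Step 1: general points.} Let $p$ be general, so that $G_p\subset SL_2$ and the twisting on $G_p$ is trivial. Near $p$, the class $e$ is that of $\CO_{\BP^1}\otimes r$ for a virtual representation $r$ of $G_p$. Perturb the restriction of $\theta$ to a generic stability condition for $G_p$ acting on $\BC^2$. Its moduli space is the minimal resolution of $\BC^2/G_p$.

An arc crossing one exceptional curve gives a family $L$ in the fiber over $p$. Up to sign, $\chi(e,L)$ is the multiplicity of that curve in the class of $\CO_0\otimes r$. All these multiplicities vanish, so $r$ is a multiple of the regular representation.

The sheaf induced from $\CO_{\BP^1}$ has its class in $N_0$, because the Euler form of the conifold vanishes. After subtracting a multiple of this class we have $e=\sum_pe_p$, where $e_p$ is supported on the orbit of $p$. Sheaves on different orbits are orthogonal. Hence $\chi(e_p,L)=0$ for every family $L$ as above centered at $p$. It remains to show, for each $p$, that the local classes with this property form an isotropic subspace.

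\emph{Step 2: removing the twist.} Let $\wh G_p$ be the central extension of $G_p\subset GL_2$. Let $C\subset\wh G_p$ be the preimage of the scalar matrices. It is abelian, since $C/\BC^*$ is cyclic. Let $\wh G'$ be its centralizer. The quotient $A=\wh G_p/\wh G'$ is abelian and acts freely on the twisted characters of $C$. So every twisted representation of $G_p$ is induced from $\wh G'$, and $\Ind\Res$ is multiplication by $|A|$ on classes.

The extension $\wh G'$ splits. Indeed, the obstruction to extending a character $\psi$ from $C$ to $\wh G'$ lies in $H^2(\wh G'/C,\BC^*)$. For a finite subgroup of $PGL_2$, this group has order at most 2 and is generated by the class of the standard projective representation. That class is the obstruction to extending the character $\phi$ by which $C$ acts on $\BC^2$. So for any twisted character $\psi$, one of $\psi$ and $\psi\phi$ extends. Thus twisted sheaves for $\wh G'$ are ordinary equivariant sheaves for a finite group $G'\subset SL_3$.

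\emph{Step 3: special points.} Perturb $\theta\circ\Ind$ to a generic stability condition for $G'$. Its moduli space $Z'$ is a crepant resolution of $\BC^3/G'$, derived equivalent to $G'$-equivariant sheaves. A general arc crossing a compact divisor of $Z'$ gives a family $L'$ whose special fiber is semistable for $\theta\circ\Ind$.

The special fiber of $\Ind L'$ is then $\theta$-semistable. Indeed, its restriction is a sum of $A$-conjugates of that of $L'$, the condition $\theta\circ\Ind$ is $A$-invariant, and $\theta\circ\Ind\circ\Res=|A|\theta$. Therefore
\[
\chi(\Res e_p,L')=\chi(e_p,\Ind L')=0.
\]
Up to sign, the left side is the multiplicity of the divisor in the class $\Res e_p$. So $\Res e_p$ is a combination of sheaves on $Z'$ supported on compact curves and points. By Riemann-Roch the Euler form of a smooth threefold vanishes on such classes. Finally $\chi(\Res e_p,\Res e_p')=|A|\,\chi(e_p,e_p')$, which proves the isotropy.
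\end{proof}

\subsection{Affine $Y$-Systems are Integrable}

We can now combine the preceding results.

\begin{thm}\label{thm:main}
The $Y$-system of every affine bigraph is Liouville integrable on $\CX=\{q=1\}$. Its $g=\frac12\rank(\Ga-\De)$ Hamiltonians can be taken to be Laurent monomials in the lattice sums $H_{\ga_D}$.
\end{thm}

\begin{proof}
Choose $G$ by Theorem \ref{thm:mckay} and $\theta$ by Proposition \ref{prop:coisotropic}. The functions $H_D=H_{\ga_D}$ are $\varphi$-invariant by Proposition \ref{prop:conserved}. Arcs through different divisors have different kernels, so Proposition \ref{prop:bracket} applies to them. Comparing leading terms by Proposition \ref{prop:leading}, we find
\[
\{H_D,H_{D'}\}=\langle d_D,d_{D'}\rangle H_DH_{D'}.
\]

The image of $\CD$ in the $2g$-dimensional symplectic space $(N/N_0)_\BQ$ is coisotropic, so it contains a Lagrangian subspace. Choose integers $m_{kD}$ such that the vectors $\sum_Dm_{kD}d_D$, for $1\le k\le g$, form a basis of this subspace. After multiplying these integers by a common factor, the products
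\[
H_k=\prod_DH_D^{m_{kD}}
\]
are rational functions on $\CX$. They are $\varphi$-invariant, and they Poisson commute.

Expand these functions in decreasing order of $\theta$. Each has a single leading monomial, and the leading exponents are linearly independent modulo $N_0$. Hence the $H_k$, together with the monomials of a basis of $N_0/\BZ\de$, have algebraically independent leading terms. They are therefore algebraically independent.
\end{proof}

\begin{example}
The matrices $\Ga$ and $\De$ are simultaneously diagonalized by the twisted characters of $G$, with eigenvalues the traces on $U$ and $W$. For $\wh E_8\otimes\wh E_8$ the two traces agree on 9 of the 81 conjugacy classes of $2I\times2I$. So there are 36 Hamiltonians on leaves of dimension 72. For the bigraph of Example \ref{ex:E6} they agree on 3 of the 17 classes which support twisted characters, and there are 7 Hamiltonians.
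\end{example}

\appendix
\section{Background on Calabi-Yau Algebras and Moduli of Modules}\label{app}

In this appendix we state the standard results used above.

The conifold algebra $\La_c=\bigoplus_{j,j'\in\{0,1\}}B_{j'-j}$ is a noncommutative crepant resolution of $B_0$. The functor $\CF\mapsto R\Ga(\CF)\oplus R\Ga(\CF(1))$ is an $SL(U)\times SL(W)$-equivariant derived equivalence from the resolved conifold to $\La_c$ \cite[\S5]{VdB}. It takes points to $\theta_1$-stable modules. A $\La$-module is the same thing as a twisted $G$-equivariant $\La_c$-module on which $\ep$ acts by $(-1)^j$ in level $j$. Extension groups over $\La$ are the invariants in those over $\La_c$. In particular $\La$ has global dimension 3, and the resolutions of its simple modules at $o$ are obtained by splicing the complexes \eqref{eq:koszul}.

The group $G/\ep$ acts faithfully on the conifold and preserves its volume form, so it fixes no divisor. Hence $R$ is Gorenstein, $\La$ is Cohen-Macaulay and Azumaya in codimension 1, and the reduced trace gives $\La\cong\Hom_R(\La,R)$. Local duality then gives the Calabi-Yau property \cite[\S3]{IR}:
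\[
\Ext^k(E,E')\cong\Ext^{3-k}(E',E)^*
\]
for finitely generated $\wh\La$-modules whose supports meet only in $o$. It also gives $\RHom_\La(T,\La)\cong T^*[-3]$ for finite-dimensional $T$.

We use the untwisted McKay correspondence in the following form \cite{BKR}, \cite[Theorem 6.3.1]{VdB}. Let $G'\subset SL_n$ be finite with $n\le3$. Consider equivariant sheaves on $\BC^n$ whose sections form the regular representation, and which are stable for a generic stability condition. The main component of their moduli space is a projective crepant resolution of $\BC^n/G'$. The universal family gives an equivalence from its derived category to that of $G'$-equivariant sheaves on $\BC^n$.

Finally, Kempf's lemma \cite[Th\'eor\`eme 2.3]{DN} concerns a reductive group acting on a variety with a good quotient. It states that an equivariant vector bundle descends to the quotient if the stabilizer of each point with closed orbit acts trivially on its fiber.

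\end{document}
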